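\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\swapnumbers
\numberwithin{equation}{section}
\makeatletter
\let\c@subsection\c@equation
\makeatother
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\MinVol}{\operatorname{MinVol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\Sat}{\operatorname{Sat}}
\newcommand{\dfn}{\textbf}

\title{Vanishing minimal volume from surgery in logarithmic codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a closed manifold $M$ of odd dimension $n\geq 51$ has zero
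minimal volume if it bounds a compact manifold $W$ with $(W,M)$ being
$(\lfloor\log_2 n\rfloor+2)$-connected. This answers Gromov's question on the
minimal volume of odd dimensional simply connected manifolds for those which
are logarithmically connected and bound a manifold of the same connectivity.
It also applies to all boundaries of Stein domains in these dimensions. The
local circle actions used for the collapse come from the Borel construction on
the space of maps out of a torus, which we study by Goodwillie calculus.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we construct collapsing metrics on manifolds which are not given
with any symmetry. We first find local circle actions up to bordism, by a
calculation in stable homotopy theory, and then carry them to the given
manifold by surgery.

\subsection{Minimal volume and $T$-structures}

The minimal volume of a closed smooth manifold was introduced by Gromov
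\cite{Gr82}:
\[
\MinVol(M):=\inf\{\,\operatorname{vol}(M,g)\mid -1\leq \sec_g\leq 1\,\}.
\]
It is positive if $M$ has a non-zero Euler characteristic, Pontryagin number,
or simplicial volume. All of these vanish when $M$ is simply connected of odd
dimension, and a question going back to Gromov asks whether every such $M$ has
$\MinVol(M)=0$.

The main source of vanishing is the following. A \dfn{$T$-structure} on $M$ is
a finite open cover with a non-trivial torus action on each open set, such that
the intersections are invariant and the actions commute there. It is
\dfn{polarized} if the actions are locally free and the joint orbits have
constant dimension on each intersection. Cheeger and Gromov \cite{CG86} proved
that a closed manifold with a polarized $T$-structure has zero minimal volume.
Partial converses, in terms of the more general $F$-structures, are due to Rong
\cite{Ro93} in dimension four and to Cheeger and Rong \cite{CR96} under a
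diameter bound.

The closest earlier work on existence is that of Paternain and Petean
\cite{PP03}. Extending Gromov's construction on odd dimensional connected sums,
they showed that $T$-structures persist under connected sum, and under surgery
on spheres which are suitably transverse to the orbits. Using the Smale--Barden
classification, they found $T$-structures on all simply connected
$5$-manifolds, polarized in many cases. In higher dimensions there are examples
assembled from explicit symmetric pieces, such as Kummer constructions
\cite{PP09} and certain exotic spheres and projective spaces \cite{To15}.

One would like a criterion that needs no explicit description of the manifold.
The model is the theorem of Gromov and Lawson \cite{GL80}, which implies that
$\partial W$ has positive scalar curvature when $W$ is built from handles of
codimension at least three.

\subsection{Aim and results of this paper}

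We prove such a criterion for minimal volume, with three replaced by a
logarithm of the dimension. Fix
\[
n\geq 51 \text{ odd},\qquad k(n):=\lfloor \log_2 n\rfloor+2.
\]
Our main result \eqref{thm:main} says that
\[
M^n=\partial W,\quad (W,M)\text{ is $k(n)$-connected}
\qquad\Longrightarrow\qquad \MinVol(M)=0.
\]
Thus $W$ may have handles of any index up to $n-k(n)$, attached in any way, and
the fundamental group is arbitrary. In particular, the minimal volume vanishes
for
\begin{itemize}
\item every $k(n)$-connected $n$-manifold which bounds a $k(n)$-connected
manifold,
\item the connected sums $M\#(-M)$ and $\#^N M$, where $M$ is any
$k(n)$-connected closed $n$-manifold and $N$ depends only on $n$,
\item some smooth structure on every stably parallelizable $k(n)$-connected
closed $n$-manifold, and
\item every $n$-dimensional boundary of a Stein domain.
\end{itemize}
We do not answer Gromov's question for all simply connected manifolds; what
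remains is described in \S\ref{sec:remarks}.

The homotopy theoretic input concerns the inclusion of constant maps
\[
F\to \Map(\T^r,F)_{h\T^r}.
\]
After passing to suitable Thom spectra, this map has Goodwillie filtration at
least $2^r$: each additional circle doubles the filtration. This is the origin
of the logarithm.

\subsection{Organization of this paper}

In \S\ref{sec:systems} we define the $T$-structures we use, and observe that
torus bundles produce them. The main theorem and its consequences are stated in
\S\ref{sec:main} and discussed in \S\ref{sec:remarks}.

In \S\ref{sec:functors} we make the homotopy theoretic calculation, which gives
a bordism version \eqref{thm:bordism} of the theorem in every dimension.
Surgery up to the middle dimension occupies
\S\S\ref{sec:tubes}--\ref{sec:surgery}, and the proof is completed in
\eqref{subsec:proof}.

\subsection{Conventions}

We write $\T\subset\C$ for the circle group. Manifolds and actions are smooth,
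and manifolds need not be orientable. ``Near $C$'' means on some neighborhood
of $C$. The results we quote from homotopy theory and differential topology are
stated in \S\ref{sec:conventions}.

\section{Circle systems and torus bundles}
\label{sec:systems}

\subsection{Families of circles}
\label{subsec:families}

Let $Z$ be a compact manifold. A \dfn{family of circles} on $Z$ is a finite
collection of pairs $(C_i,\xi_i)$, where $C_i$ is closed and $\xi_i$ generates
an action of $\T$ on an open set containing $C_i$, such that for all $i,l$:
\begin{itemize}
\item $C_i\cap C_l$ is invariant under the $i$th action, and
\item $[\xi_i,\xi_l]=0$ near $C_i\cap C_l$.
\end{itemize}
We call the indices \dfn{colors}, and put $C_I=\bigcap_{i\in I}C_i$ and
$I(z)=\{i\mid z\in C_i\}$. The torus $\T^I$ acts on $C_I$. The \dfn{orbit} of
$z$ is $\T^{I(z)}z$, and $I(-)$ is constant on it. We write $\Sat(A)$ for the
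union of the orbits meeting $A$, and call $A$ \dfn{saturated} if $A=\Sat(A)$.
Since the $C_i$ are closed, $\Sat(A)$ is compact when $A$ is.

A function $\phi$ is \dfn{invariant} if $\xi_i\phi=0$ near $C_i$ for every $i$.
The orbit of $z$ has arbitrarily small neighborhoods on which $\T^{I(z)}$ acts
and which miss $C_l$ for $l\notin I(z)$; call these \dfn{good}. A
$\T^{I(z)}$-invariant function with compact support in a good neighborhood is
invariant. Hence every cover by good neighborhoods has a subordinate invariant
partition of unity.

\subsection{Circle systems}

A \dfn{circle system} on a closed manifold is a family of circles together with
invariant functions $\rho_i\geq0$, such that $C_i=\supp\rho_i$, the sum
$\sum\rho_i$ is everywhere positive, and $\T^I$ acts freely on $C_I$ for each
$I$. Invariance of the $\rho_i$ already implies that of the sets
$C_i\cap C_l$. We allow $\rho_i=0$. Two colors with disjoint supports can be
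\dfn{merged} into one, by adding their functions.

The open sets $U_i=\{\rho_i>0\}$ of a circle system, with their circle actions,
form a polarized $T$-structure. We put $U_I=\bigcap_{i\in I}U_i$.

\subsection{Rotation about zero sets}

Let $\phi_1,\dots,\phi_s\colon Z\to\C$ have zero sets $F_a$ in the interior of
$Z$. We call the functions \dfn{transverse} if $0$ is a regular value of
$\phi_J=(\phi_a)_{a\in J}$ for every $J$. The next lemma is an equivariant form
of the familiar torus actions near a normal crossings divisor; compare
\cite{Cl77}.

\begin{lemma}\label{lem:rotate}
Let $Z$ carry a family of circles, and let $\phi_1,\dots,\phi_s$ be transverse.
Suppose that near each $C_i\cap F_a$, the $i$th action multiplies $\phi_a$ by a
character of $\T$. Then the family can be enlarged by pairs $(F_a,R_a)$, where
the action $R_a$ fixes $F_a$ pointwise, multiplies $\phi_a$ by the standard
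character, and preserves $\phi_b$ near $F_a\cap F_b$ for $b\neq a$.
\end{lemma}

\begin{proof}
We add the $R_a$ one at a time; the hypothesis persists after each addition.

Let $z\in F_a$ and $J=\{b\mid z\in F_b\}$. On a small good neighborhood of the
orbit of $z$, missing $F_b$ for $b\notin J$, the map $\phi_J$ is a
$\T^{I(z)}$-equivariant submersion to a representation $\C^J$. Using an
invariant metric, lift the constant vector fields along the $a$th factor. This
gives vector fields $X_w$, real linear in $w\in\C$, with
\[
d\phi_a(X_w)=w,\qquad d\phi_b(X_w)=0\quad(b\in J,\ b\neq a),\qquad
t_*X_w=X_{tw}\quad(t\in\T^{I(z)}).
\]
Patch these with an invariant partition of unity. Then the first identity holds
near $F_a$, the second near $F_a\cap F_b$, and the third, for the $i$th circle,
near $F_a\cap C_i$.

Flowing along $X_w$ for unit time from points of $F_a$ identifies a
neighborhood of $F_a$ with $F_a\times\{|w|<\epsilon\}$. In these coordinates
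$\phi_a=w$, the function $\phi_b$ is independent of $w$ near $F_a\cap F_b$, and
the $i$th circle acts by $(y,w)\mapsto(ty,tw)$ near $F_a\cap C_i$. Let $R_a$
rotate $w$.
\end{proof}

\begin{prop}\label{prop:divisor}
Let $V$ be a compact manifold, and $P\to V$ a principal $\T^r$-bundle with a
section over $\partial V$. The section extends over a compact codimension zero
submanifold $X\subseteq V$, with $\partial X=\partial V\sqcup Z$, such that $Z$
has a circle system with $r$ colors.
\end{prop}

\begin{proof}
Choose generic sections of the $r$ associated line bundles which extend the
given trivializations. We regard them as transverse functions
$\phi_a\colon P\to\C$ with $\phi_a(tp)=t_a\phi_a(p)$. Apply \eqref{lem:rotate}
to the family of $r$ circles acting on all of $P$. The actions $R_a$ commute
with $\T^r$, so they descend to $V$, as do the functions $|\phi_a|$.

Let $g\colon[0,\infty)\to[0,1]$ be smooth, with $g(0)=0$ and $g=1$ on
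$[1,\infty)$. Set
\[
g_a=g(|\phi_a|^2/\epsilon^2),\qquad h=g_1\cdots g_r.
\]
For small $\epsilon$ we have $h=1$ near $\partial V$, and on
$\{|\phi_b|<2\epsilon\}$ the action $R_b$ preserves every $g_a$. Choose a
regular value $\delta\in(0,1)$ of $h$, and put $X=\{h\geq\delta\}$ and
$Z=\{h=\delta\}$. No $\phi_a$ vanishes over $X$, which gives the section. On
$Z$ we take the functions $\rho_a=1-g_a$ and the actions $R_a$.

It remains to check freeness. Suppose $t'\in\T^I$ fixes a point of
$C_I\subseteq Z$ lying under $p\in P$. Then $R(t')p=tp$ for some $t\in\T^r$,
and evaluating $\phi_a$ shows that $t_a=t'_a$ for $a\in I$. But $R(t')$ moves
$p$ by $O(\epsilon)$, and $\T^r$ acts freely on the compact manifold $P$. So
for small $\epsilon$ the whole stabilizer lies in a small neighborhood of the
identity, and is therefore trivial.
\end{proof}

\section{Boundaries with zero minimal volume}
\label{sec:main}

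Throughout this section $n\geq51$ is odd and $k=\lfloor\log_2n\rfloor+2$.

\begin{thm}\label{thm:main}
Let $W$ be a compact $(n+1)$-manifold with boundary $M$, and suppose that
$(W,M)$ is $k$-connected. Then $M$ has a polarized $T$-structure, and hence
$\MinVol(M)=0$.
\end{thm}

\begin{cor}
If $W^{n+1}$ is built from finitely many handles of index at most $n-k$, then
$\MinVol(\partial W)=0$. In particular, this holds if $W$ is a Stein domain.
\end{cor}

\begin{proof}
The dual handles have index at least $k+1$, so $(W,\partial W)$ is
$k$-connected. A Stein domain is built from handles of index at most
$(n+1)/2\leq n-k$.
\end{proof}

Let $\Omega_n^{\langle k+1\rangle}$ be the bordism group of $n$-manifolds whose
stable normal bundle is lifted to the $k$-connected cover
$BO\langle k+1\rangle$. This space has finite type and no rational cohomology
in odd degrees, so the group is finite. Let $N$ be its order. An oriented
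$k$-connected closed $n$-manifold has a canonical class in this group.

\begin{cor}\label{cor:connected}
Let $M$ be a $k$-connected closed $n$-manifold.
\begin{enumerate}
\item If $[M]=0$ in $\Omega_n^{\langle k+1\rangle}$, then $\MinVol(M)=0$.
\item We always have $\MinVol(M\#(-M))=0$ and $\MinVol(\#^NM)=0$.
\item If $M$ is stably parallelizable, then $\MinVol(M\#\Sigma)=0$ for some
homotopy sphere $\Sigma$. In particular, $M$ is homeomorphic to a manifold of
zero minimal volume.
\end{enumerate}
\end{cor}

\begin{proof}
By surgery below the middle dimension, a null-bordism $W$ can be made
$k$-connected. Then $(W,M)$ is $k$-connected, which gives (1). Part (2) follows
because connected sum represents addition. For (3), an odd dimensional framed
manifold is framed bordant to a homotopy sphere \cite[\S6]{KM63}; let $\Sigma$
be the negative of this sphere.
\end{proof}

\subsection{Outline of the proof}

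We first show that $M$ is bordant, over $M$ and compatibly with normal bundles,
to a manifold $Z$ having a circle system with $k-2$ colors. This is a case of
\eqref{thm:bordism}. The bordism can be arranged to consist of handles of index
at most $(n+1)/2$ attached to $Z$. We then show \eqref{prop:surgery} that a
circle system with few colors can be carried across such a bordism.

\section{Remarks on the method}
\label{sec:remarks}

\subsection{Remarks on connectivity}

Our calculation with the Taylor tower \eqref{prop:doubling} holds for all
spaces $F$. Connectivity enters only through convergence of the tower for
$\Map(\T^r,F)$, for which we need $F$ to be $r$-connected. We use about
$\log_2n$ circles, so the argument gives no conclusion for a manifold which is
merely simply connected. We do not know whether the logarithm in
\eqref{thm:main} is necessary.

\subsection{Remarks on bordism classes and dimensions}

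Our tori map into the homotopy fibers of $M\to W$. For this reason we say
nothing about a $k$-connected manifold whose class in the finite group
$\Omega_n^{\langle k+1\rangle}$ is non-zero, beyond parts (2) and (3) of
\eqref{cor:connected}. The assumptions that $n$ is odd and at least $51$ enter
only in the surgery step. We have not tried to optimize the number $51$.

\section{Some functors and their Taylor towers}
\label{sec:functors}

\subsection{The functors $G_r$}

For an unbased space $F$, let $\widetilde F$ be the fiber of
$\Sigma^\infty_+F\to\mathbb S$. For a spectrum $E$ with $\T$-action, put
\[
QE:=(S^{2-\C}\wedge E)_{h\T},
\]
where $\C$ is the standard representation. Inclusion of a fiber gives a map
$E\to QE$. By \eqref{subsec:tate}, there is a natural factorization
\begin{equation}\label{eq:factor}
\bigl(E^{h\T}\to E\to QE\bigr)\simeq\bigl(E^{h\T}\to E^{t\T}\to QE\bigr).
\end{equation}

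We define functors from spaces to spectra by
\[
\Phi_r(F):=\widetilde{\Map(\T^r,F)},\qquad
G_r:=(S^{2r-\C^r}\wedge\Phi_r)_{h\T^r},\qquad
H_r:=(S^{2r-\C^r}\wedge\Phi_{r+1})_{h\T^r}.
\]
Each vanishes on a point. The last circle of $\T^{r+1}$ acts on $H_r$, and
$G_{r+1}=QH_r$. Maps which are constant along that circle give a natural
transformation $G_r\to H_r^{h\T}$, and hence
\[
G_r\to H_r^{h\T}\to H_r\to QH_r=G_{r+1}.
\]
The composite $G_0\to G_r$ is induced by the inclusion of constant maps.

\subsection{The Tate construction halves degree}

Write $P_d$ for the $d$-excisive approximation. That Tate constructions lower
the degree of polynomial functors is an idea of McCarthy \cite{Mc01} and Kuhn
\cite{Ku04}. Here is the form we need.

\begin{lemma}\label{lem:tate}
For $d\geq1$, the functor $(P_{2d-1}H_r)^{t\T}$ is $(d-1)$-excisive.
\end{lemma}

\begin{proof}
The Tate construction is exact, so it suffices to treat each layer of degree
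$1\leq j<2d$. Put $K=\T^{r+1}$. By \eqref{subsec:calculus}, this layer is the
value at $A=\widetilde F$ of
\[
\Lambda(A^{\wedge j}),\qquad
\Lambda(-):=\bigl(S^{2r-\C^r}\wedge D(K^j/\Delta)\wedge -\bigr)_{h(\T^r\times\Sigma_j)}.
\]
Since $F\mapsto\widetilde F$ preserves pushouts, we may work with a strongly
cocartesian $d$-cube of spectra $\{A_I\}$. We must show that
$\Lambda(-)^{t\T}$ kills the total cofiber of $\{A_I^{\wedge j}\}$.

Put $B_0=A_\varnothing$, and let $B_l$ be the cofiber of
$A_\varnothing\to A_{\{l\}}$. Each $A_I$ has a natural two step filtration,
with associated graded $B_0\vee\bigvee_{l\in I}B_l$. Hence the total cofiber
has a finite $\Sigma_j$-equivariant filtration with associated graded
\[
\bigvee_u B_{u(1)}\wedge\dots\wedge B_{u(j)},
\]
where $u\colon\{1,\dots,j\}\to\{0,\dots,d\}$ ranges over the functions taking
all of the values $1,\dots,d$. Because $j<2d$, one of these values is taken
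exactly once, so the stabilizer of $u$ fixes a letter. Thus each filtration
quotient is a finite wedge of spectra induced from $\Sigma_{j-1}$.

Translating the last point of a configuration to the identity gives
$K^j/\Delta\approx K_+\wedge C$, where $K$ acts only on the first factor and
$\Sigma_{j-1}$ only on the second. Since $D(K_+)\simeq\Sigma^{-r-1}K_+$, the
value of $\Lambda$ on the spectrum induced from a $\Sigma_{j-1}$-spectrum $B$
is a shift of
\[
\T_+\wedge(DC\wedge B)_{h\Sigma_{j-1}}.
\]
This is an induced $\T$-spectrum, so its Tate construction vanishes.
\end{proof}

\begin{prop}\label{prop:doubling}
The natural transformation $G_0\to G_r\to P_{2^r-1}G_r$ is null.
\end{prop}

\begin{proof}
For $r=0$ the target is zero. Assume the statement for $r$, put $d=2^r$, and
let $J$ be the fiber of $G_r\to P_{d-1}G_r$. Then $G_0\to G_r$ lifts to $J$,
and $P_{d-1}J=0$.

Let $E=P_{2d-1}H_r$, so that $QE=P_{2d-1}G_{r+1}$. The map $J\to QE$ factors
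through $E^{h\T}$, and hence through $E^{t\T}$ by \eqref{eq:factor}. By
\eqref{lem:tate} and the universal property of $P_{d-1}$, it therefore factors
through $P_{d-1}J=0$.
\end{proof}

\subsection{Circle systems up to bordism}

For a space $Y$ with a stable vector bundle $\nu$, write $\Omega_n(Y;\nu)$ for
the bordism group of closed manifolds mapping to $Y$, with stable normal bundle
identified with the pullback of $\nu$. The following theorem holds in all
dimensions. Its proof is an integral, several circle analogue of Goodwillie's
theorem that the periodic equivariant rational homology of a free loop space
depends only on the fundamental group \cite{Go85}.

\begin{thm}\label{thm:bordism}
Let $B\to Y$ be a fibration with $(k-1)$-connected fibers, and let $\nu$ be a
stable vector bundle on $Y$. Suppose that $1\leq r<k$ and $n<2^r(k-r)$. Then
every element of the kernel of
\[
\Omega_n(B;\nu)\to\Omega_n(Y;\nu)
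\]
is represented by a manifold having a circle system with $r$ colors.
\end{thm}

\begin{proof}
Give $\nu$ virtual dimension zero, and write $F_y$ for the fiber over $y$. Let
\[
B_r:=\Map_Y(\T^r,B)_{h\T^r}
\]
be the Borel construction on the fiberwise mapping space. It carries line
bundles $L_1,\dots,L_r$, and the virtual bundle
$\nu_r=\nu+\sum(\underline{\C}-L_a)$. The spectrum
\[
\mathcal G_r:=\operatorname*{hocolim}_{y\in Y}\ S^{\nu_y}\wedge G_r(F_y)
\]
is the fiber of the map of Thom spectra
$B_r^{\nu_r}\to(Y\times B\T^r)^{\nu_r}$.

The null-homotopy of \eqref{prop:doubling} is natural in $F$. So
$\mathcal G_0\to\mathcal G_r$ factors through the analogous colimit formed from
the fiber of $G_r\to P_{2^r-1}G_r$. By \eqref{subsec:calculus}, that fiber has
no homotopy below degree $2^r(k-r)$ when evaluated on $F_y$, and colimits
preserve this property. Hence $\pi_n\mathcal G_0\to\pi_n\mathcal G_r$ is zero.

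An element $[M]$ of the kernel comes from $\pi_n\mathcal G_0$, and so maps to
zero in $\Omega_n(B_r;\nu_r)$. Thus $M=\partial V$, where $V$ is compact and is
equipped with
\begin{itemize}
\item a map $g\colon V\to Y$, and a principal $\T^r$-bundle $P\to V$
trivialized over $M$,
\item a map $P\to B$ covering $g$, whose restriction to $M\times\T^r$ is the
projection followed by the given map $M\to B$, and
\item an identification of its stable normal bundle with
$g^*\nu+\sum(\underline{\C}-L_a)$, extending that of $M$.
\end{itemize}
Take $X\subseteq V$ as in \eqref{prop:divisor}. The section of $P$ over $X$
lifts $g$ to $B$, and also trivializes the $L_a$. So $X$ is a
$(B,\nu)$-bordism from $M$ to $Z$.
\end{proof}

\section{Moving a submanifold into a tube}
\label{sec:tubes}

Let $Z$ be a closed manifold of dimension $n=2q+1$ with a circle system. A
color $i$ \dfn{occurs} in an open set if $C_i$ meets that set.

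Let $S\subset Z$ be a compact submanifold of codimension $c$, possibly
disconnected or with boundary, with a framing $e_1,\dots,e_c$ of its normal
bundle. A \dfn{tube} for $S$ is a saturated open set
\[
U\approx \Int S\times\T\times\R^{c-1}
\]
in which just one color occurs, acting by rotation of $\T$. We require that
$\Int S$ correspond to $\Int S\times\{(1,0)\}$, with framing homotopic to the
product framing.

\begin{prop}\label{prop:tube}
Let $\Omega\subseteq Z$ be a saturated open set in which only the colors
$1,\dots,m$ occur, where $2\leq m\leq q-3$. Let $S\subset\Omega$ be a compact
framed submanifold of dimension $j\leq q$, closed if $j=q$. After an isotopy
with compact support in $\Omega$, the submanifold $S$ has a tube in $\Omega$
with respect to a new circle system on $Z$.

The new system has one additional color if $j<q$, and three if $j=q$. These are
supported in $\Omega$, and one of them is the color of the tube. The set
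$\Omega$ remains saturated, and no further old colors occur in it.
\end{prop}

The proof takes up the rest of this section. We put $S$ inside the zero sets of
invariant functions, and replace the old colors by rotation about these zero
sets.

\subsection{Making $S$ transverse to the orbits}
\label{subsec:transverse}

Choose pointwise independent vector fields $\hat\xi_1,\dots,\hat\xi_m$ along
$S$ with $\hat\xi_i=\xi_i$ on $S\cap C_i$. Generic extensions have this
property: the vectors prescribed at any point are independent, and among their
completions to an $m$-tuple the dependent ones have codimension $n-m+1>j$.

We have $c\geq q+1\geq m+4$. The space of $m$-frames in $\R^n$ is
$(n-m-1)$-connected, and $n-m-1\geq j$. So the frames
$(\hat\xi_1,\dots,\hat\xi_m)$ and $(e_5,\dots,e_{m+4})$ of $TZ|_S$ are
homotopic. Covering the homotopy by automorphisms of $TZ|_S$, we deform the
plane field $TS\oplus\langle e_1,\dots,e_4\rangle$ to one which meets the span
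of the $\hat\xi_i$ only in zero.

Thicken $S$ along $e_1,\dots,e_4$ to a small embedded $S\times D^4$. The
$(j+4)$-planes at points $z\in\Omega$ which meet
$\langle\xi_i(z)\mid i\in I(z)\rangle$ only in zero form an open set. Apply
Gromov's theorem \eqref{subsec:topology}(1) to a slightly larger open manifold
containing $S\times D^4$. After an isotopy in $\Omega$, no non-zero tangent
vector of $S\times D^4$ is tangent to an orbit. Write $w_1,w_2$ for the complex
coordinates on $D^4$.

\subsection{Orbits which meet $S$ twice}

We perturb the embedding slightly, keeping the last condition. By multijet
transversality we may assume, for every $I$, that the branches of the immersion
$S\cap U_I\to U_I/\T^I$ are in general position at its double and triple
points. Then the pairs of distinct points with the same image form a manifold
$\Delta_I$ of dimension $2j-n+|I|$. The triples form a manifold of dimension
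$3j-2n+2|I|$.

For $I\subseteq I'$, the equations
\[
\rho_i=\rho_l>0\qquad(i,l\in I')
\]
impose $|I'|-1$ conditions. By Sard's theorem, after multiplying the $\rho_i$
by suitable positive constants, they are transverse on all of these manifolds.
Now consider the family of circles with the smaller closed sets
\[
C_i':=\{\,z\mid\rho_i(z)\geq\rho_l(z)\text{ for all }l\,\}\subseteq U_i.
\]
We call this the \dfn{thin family}. Two distinct points of $S$ on one thin
orbit are \dfn{twins}.

The solutions of the equations in $\Delta_I$ have dimension
$2j-n+1+|I|-|I'|$. So there are no twins if $j<q$. If $j=q$, solutions exist
only for $I=I'$, and are isolated. A limit of pairs of twins is again a
solution: it cannot lie on the diagonal, because immersions are locally
injective. So there are only finitely many pairs. Distinct unordered pairs are
disjoint, since the triples on a thin orbit have dimension
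$3q-2n+|I|+1=|I|-q-1<0$.

If $j<q$, put $A_1=S$; in what follows the index $a$ then takes only the value
$1$. If $j=q$, choose one point of each pair. Let $A_2$ be a union of small
closed discs about the chosen points, and $A_1$ the complement of smaller open
discs. In both cases the interiors of the $A_a$ in $S$ cover $S$, and each thin
orbit meets each $A_a$ at most once.

\subsection{Invariant functions vanishing on $S$}

Here orbits and invariance refer to the thin family. Let $z\in A_a$. By
\eqref{subsec:transverse}, a good neighborhood of the orbit of $z$ has a
torus-invariant function to $\C$ which equals $w_a$ on a neighborhood of $z$ in
$S\times D^4$. Shrink the good neighborhood so that it lies in $\Omega$ and
meets $A_a$ only where this equality holds.

Patch these functions, together with the constant $1$ off $\Sat(A_a)$, using an
invariant partition of unity. We get an invariant function
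$\phi_a\colon Z\to\C$, equal to $1$ outside $\Omega$, such that
\begin{equation}\label{eq:coordinate}
\phi_a=w_a\quad\text{on a neighborhood of $A_a$ in $S\times D^4$.}
\end{equation}
In particular $\phi_a$ is a submersion along $\Sat(A_a)$.

When $j=q$, the pair $(\phi_1,\phi_2)$ is a submersion along
$\Sat(A_1)\cap\Sat(A_2)$. On an orbit through $A_1\cap A_2$ this follows from
\eqref{eq:coordinate}. On an orbit through twins, the components of $d\phi_1$
and $d\phi_2$ are conormal to the two branches of $S$ in $U_I/\T^I$,
respectively. These conormal spaces meet only in zero, since the branches are
transverse.

Add to $\phi_a$ a small generic combination of finitely many invariant bump
functions which vanish near $\Sat(A_a)$. By Sard's theorem the $\phi_a$ become
transverse everywhere, with zero sets $F_a\subset\Omega$.

Finally, replace $\rho_i$ by $\rho_i\prod_l g((\rho_i-\rho_l)/\delta)$, where
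$g\geq0$ is smooth, zero on $(-\infty,-1]$ and positive on $[0,\infty)$. This
is again a circle system, and its supports shrink to the $C_i'$ as
$\delta\to0$. For small $\delta$ the $\phi_a$ are therefore invariant for it.

\subsection{The new colors}
\label{subsec:shells}

Apply \eqref{lem:rotate} to obtain rotations $R_a$ near $F_a$. These need not
preserve the $\rho_i$, so we average. Let $\mu_a$ denote the average over
$R_a$, and let $\chi\colon[0,\infty)\to[0,1]$ be smooth, equal to $1$ on
$[0,1]$ and to $0$ on $[2,\infty)$. For each $a$ in turn, replace $\rho_i$ by
\[
\chi(|\phi_a|/\epsilon)\,\mu_a\rho_i+\bigl(1-\chi(|\phi_a|/\epsilon)\bigr)\rho_i .
\]
The orbits over which we average have diameter $O(\epsilon)$. The invariance,
commutation and freeness conditions hold on fixed neighborhoods of the relevant
intersections of the $C_i$ and $F_a$. For small $\epsilon$, the corresponding
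intersections of the new supports, and these orbits, stay in those
neighborhoods. So we again have a circle system, for which the $\phi_a$ are
invariant. Each $\rho_i$ is now $R_a$-invariant on $\{|\phi_a|<\epsilon\}$. The
second averaging does not disturb the first, because near $F_1\cap F_2$ the
rotations commute and preserve both $|\phi_a|$.

Choose $\beta\colon\R\to[0,1]$ smooth, supported in $[1,5]$ and equal to $1$ on
$[2,4]$. For small $\lambda>0$, put $\beta_a=\beta(|\phi_a|/\lambda)$, and take
the functions and actions
\[
\Bigl(\rho_i\prod_a(1-\beta_a),\ \xi_i\Bigr),\qquad(\beta_a,\ R_a).
\]
This is a circle system. To check freeness, note that $\phi_a\neq0$ on
$\supp\beta_a$, that $R_a$ rotates $\phi_a$, and that the other colors preserve
it there. So a stabilizer has trivial components in the new circles, and hence
is trivial. The set $\Omega$ is still saturated, since any enlarged orbit stays
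where some $|\phi_a|$ is small. No old color occurs in the \dfn{shell}
$\{2\lambda<|\phi_a|<4\lambda\}$.

\subsection{Coordinates near $S$}

Choose compact sets $A_a'$ in the interior of $A_a$ whose interiors still cover
$S$; if $j<q$, then $A_1'=S$. Write
$(w_1,w_2,v)\in\C\times\C\times\R^{c-4}$ for the coordinates which the framing
gives on the normal bundle of $S$. By \eqref{eq:coordinate}, after adding to
$w_a$ a linear function of $v$ we have $w_a=d\phi_a$ over $A_a$.

The action $R_a$ fixes $A_a$. On the normal bundle over $A_a$, it fixes
$\ker w_a$ and rotates a complementary plane $\Pi_a$. For each $a$ in turn,
subtract from the other coordinates real linear functions of $w_a$, supported
over $A_a$, so that they vanish on $\Pi_a$ over $A_a'$. Over $A_1\cap A_2$ we
already have $w_b(\Pi_a)=0$ for $b\neq a$. So these changes preserve the
identities $w_b=d\phi_b$, and the second does not undo the first. Each change
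is unipotent, so the homotopy class of the framing is unaffected.

Transfer the coordinates to a neighborhood of $S$, using the exponential map of
a metric which is $R_a$-invariant near $F_a$ for each $a$. We obtain
coordinates $(y,w_1,w_2,v)$, with $y\in S$, such that
\begin{itemize}
\item for $y\in A_a'$, the action $R_a$ rotates $w_a$ and fixes the other
coordinates, and
\item for $y\in A_a$, we have $\phi_a=w_a+O(|(w_1,w_2,v)|^2)$.
\end{itemize}
These coordinates do not depend on $\lambda$.

\begin{proof}[Proof of \eqref{prop:tube} for $j<q$]
For small $\lambda$, the set
\[
\{\,y\in\Int S,\quad 2.5\lambda<|w_1|<3.5\lambda,\quad|(w_2,v)|<\lambda\,\}
\]
lies in the shell. It is a tube for the parallel copy
$\{w_1=3\lambda,\ w_2=0,\ v=0\}$ of $S$.
\end{proof}

\begin{proof}[Proof of \eqref{prop:tube} for $j=q$]
Here the two shells may cross, and we must decide which color to keep. Choose
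$\tau\colon S\to[0,1]$ equal to $0$ near $S\smallsetminus\Int A_2'$ and to $1$
near $S\smallsetminus\Int A_1'$. Regard it as a function of $y$ near $S$. It is
locally constant except over $A_1'\cap A_2'$, so it is preserved near $S$ by
both rotations, where they are defined. Using a partition of unity for the
family $\{(F_1,R_1),(F_2,R_2)\}$, extend it to a function $Z\to[0,1]$ which is
invariant for that family.

Let $\gamma\colon\R\to[0,1]$ be smooth, with compact support in $(2,4)$ and
equal to $1$ on $[2.4,3.6]$. Let $\eta\colon[0,1]\to[0,1]$ be smooth, with
$\eta(0)=1$ and $\eta=0$ on $[1/3,1]$. Replace $\beta_1,\beta_2$ by
\[
\beta_1\cdot\bigl(1-\gamma(|\phi_2|/\lambda)\,\eta(1-\tau)\bigr),\qquad
\beta_2\cdot\bigl(1-\gamma(|\phi_1|/\lambda)\,\eta(\tau)\bigr).
\]
The new factors are $1$ near the supports of the old colors, and for small
$\lambda$ they are invariant under the new ones. Where one factor vanishes, the
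other new function equals $1$. So we still have a circle system.

Since $c\geq6$, we may write $v=(w_3,v')$ with $w_3\in\C$. Put
\[
N=\{\,2.5\lambda<|w_1|,|w_2|,|w_3|<3.5\lambda,\quad |v'|<\lambda\,\}.
\]
For small $\lambda$ this lies in the union of the shells, so no old color
occurs in it. On $N$ the two new functions are $1-\eta(1-\tau(y))$ and
$1-\eta(\tau(y))$. They depend only on $y$, and the $a$th is supported over
$\Int A_a'$, where $R_a$ is the rotation of $w_a$.

Add a third color, which rotates $w_3$. For its function
$\beta_3\colon Z\to[0,1]$ take a function of $(|w_1|,|w_2|,|w_3|,v')$ with
compact support in $N$, equal to $1$ near $(3\lambda,3\lambda,3\lambda,0)$.
Multiply the other two new functions by $1-\beta_3$. This is a circle system,
and only the third new color occurs near
\[
\{\,w_1=w_2=3\lambda,\quad |w_3|=3\lambda,\quad v'=0\,\}\approx S\times\T .
\]
A product neighborhood of this set is a tube for a parallel copy of $S$.
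\end{proof}

\section{Surgery on circle systems and proof of \eqref{thm:main}}
\label{sec:surgery}

We continue to assume that $n=2q+1$.

\subsection{Surgery in a tube}

The following local models are in the spirit of those in \cite{Gr82} and
\cite[\S5]{PP03}.

\begin{lemma}\label{lem:local}
Let $S^j\subset Z$ be a framed sphere with $j\leq q$ and with a tube $U$. The
result of surgery on $S^j$ has a circle system which agrees with the given one
outside a compact subset of $U$. It has two additional colors, supported in the
surgered tube.
\end{lemma}

\begin{proof}
Let $v$ be the coordinate on $\R^{c-1}$. Let $A$ be the complement in
$\T\times\R^{c-1}$ of a small open round disc about $(1,0)$. The surgered tube
is
\[
U'=(S^j\times A)\cup(D^{j+1}\times S^{c-1}).
\]
Change the function of the tube's color so that on $|v|\leq3$ it depends only
on $|v|$, and is positive there exactly when $|v|>1$. It remains to cover the
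part $|v|\leq1$, including the handle.

Suppose that $j$ is odd, so that $c-1$ is odd too. On the handle and a collar
of it, use the Hopf action on $S^{c-1}$, with a function of the collar
coordinate. On the part of $S^j\times A$ where $|v|<2$, with a smaller collar
removed, use the Hopf action on $S^j$. For this color take a function on $A$
which depends only on $|v|$ near $|v|\geq1$, and only on the collar coordinate
near the collar. On each overlap the two circles act freely on different
factors of a product.

Suppose that $j$ is even, and write $\R^{c-1}=\C^s$. Scalar multiplication on
$\C^s$ acts on $A$ and on $S^{c-1}\subset\R\times\C^s$, hence on $U'$. This
action is free away from its fixed set
\[
\Sigma=(S^j\times[0,1])\cup(D^{j+1}\times S^0)\approx S^{j+1}.
\]
The coordinate $v$ trivializes the normal bundle of $\Sigma$ equivariantly, so
$\Sigma$ has a small equivariant neighborhood $\Sigma\times D^{2s}$. There we
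use the Hopf action on the odd dimensional sphere $\Sigma$. On $\{|v|<2\}$,
with a smaller neighborhood of $\Sigma$ removed, we use scalar multiplication.
Choose functions which depend only on the radius near $\Sigma\times D^{2s}$,
and only on $|v|$ near $|v|\geq1$, and which are constant in between. Again the
actions on overlaps commute and are jointly free.
\end{proof}

\subsection{Counting colors}
\label{subsec:count}

Let $\Omega$ be saturated, with only the colors $1,\dots,m$ occurring in it,
where $2\leq m\leq q-3$. Consider disjoint framed spheres in $\Omega$, all of
one dimension $j<q$. Apply \eqref{prop:tube} to their union, and then
\eqref{lem:local} to each. The color of the tubes can be merged with color
$m+1$, if there is one, since that color does not occur in $\Omega$. The colors
added by \eqref{lem:local} can be merged with colors $1$ and $2$, since these
do not occur in the tubes. So after the surgeries, only the colors
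$1,\dots,m+1$ occur in the surgered $\Omega$, which is again saturated.

One new color for each dimension would be slightly too many to allow surgery in
dimension $q$. We save colors by performing the low dimensional surgeries
inside a single tube.

\begin{prop}\label{prop:surgery}
Let $Z^{2q+1}$ have a circle system with $p$ colors, where $p\geq6$ and $q>4p$.
Let $X$ be a cobordism from $Z$ to $M$, built on $Z$ from handles of index at
most $q+1$. Then $M$ has a circle system.
\end{prop}

\begin{proof}
Attach the handles in order of index. A $0$-handle adds a sphere $S^n$, which
we give the Hopf action and color $1$.

We treat the indices $1,\dots,p$ as one group, and $p+1,\dots,2p$ as another.
Let $l\in\{p,2p\}$ be the top index of the current group, and $Z'$ the manifold
reached so far. Take a handle decomposition of $Z'$, and let $N$ be the union
of its handles of index less than $l$. The complement of $N$ is a neighborhood
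of a complex of dimension at most $n-l$. By general position, each attaching
sphere in the group can in turn be isotoped out of this complement. So all
surgeries of the group take place inside $N$.

By \eqref{subsec:topology}(2), we have $N\approx S\times D^{n-2l}$ with
$\dim S=2l<q$. Apply \eqref{prop:tube} to $S$, with $\Omega=Z'$, at the cost of
one color. Shrink $N$ into the resulting tube $U$ by an isotopy, and renumber
the colors so that $U$ has color $1$. Now apply \eqref{subsec:count} once for
each of the $p$ indices in the group, starting from $\Omega=U$ and $m=2$. This
uses only the colors $1,\dots,p+2$.

Thus the whole manifold has at most $p+2$ colors after the first group, and at
most $p+3\leq q-3$ after the second. For the indices $2p+1,\dots,q$, apply
\eqref{subsec:count} with $\Omega$ the whole manifold. The number of colors is
then at most
\[
(p+3)+(q-2p)=q-p+3\leq q-3.
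\]
So \eqref{prop:tube} applies to the union of the attaching $q$-spheres of the
remaining handles, and \eqref{lem:local} finishes the proof.
\end{proof}

\subsection{Proof of the main theorem}
\label{subsec:proof}

\begin{proof}[Proof of \eqref{thm:main}]
We may assume that $W$, and hence $M$, is connected. Let $\nu$ be the stable
normal bundle of $W$, and replace $M\to W$ by a fibration $B\to W$. Its fibers
are $(k-1)$-connected. The class of $M$ in $\Omega_n(B;\nu)$ maps to zero in
$\Omega_n(W;\nu)$.

Put $r=k-2=\lfloor\log_2n\rfloor$, so that $n<2^{r+1}=2^r(k-r)$. By
\eqref{thm:bordism} there is a cobordism $X$ from $M$ to a manifold $Z$ having
a circle system with $r$ colors. Since $B\simeq M$, it comes with a map
$f\colon X\to M$ which is the identity on $M$, and which pulls back $\nu|_M$ to
the stable normal bundle of $X$.

By \eqref{subsec:topology}(3), surgery on the interior of $X^{2q+2}$ makes $f$
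a $(q+1)$-connected map. Then the inclusion $M\to X$ is an isomorphism on
$\pi_i$ for $i\leq q$, so $(X,M)$ is $q$-connected. By
\eqref{subsec:topology}(4), $X$ is built on $M$ from handles of index at least
$q+1$. Dually, it is built on $Z$ from handles of index at most $q+1$.

Let $p=\max(r,6)$. For $n\geq51$ we have $n\geq8p+3$, that is, $q>4p$. Hence
$M$ has a circle system by \eqref{prop:surgery}. This is a polarized
$T$-structure, and $\MinVol(M)=0$ by \cite{CG86}.
\end{proof}

\section{Conventions and quoted results}
\label{sec:conventions}

\subsection{Spectra with circle action}
\label{subsec:tate}

Functors and natural transformations are taken between the $\infty$-categories
of spaces and spectra. An action of $G$ on a spectrum is a functor out of $BG$,
and $D$ denotes the Spanier--Whitehead dual.

For a spectrum $E$ with $\T$-action, $E^{t\T}$ is the cofiber of the norm map
$\Sigma E_{h\T}\to E^{h\T}$. It is exact in $E$, and vanishes on induced
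spectra $\T_+\wedge E'$ \cite[\S I.4]{NS18}. The composite of the norm with
$E^{h\T}\to E$ is the circle transfer. Smashing the cofiber sequence
$\T_+\to S^0\to S^{\C}$ with $S^{2-\C}\wedge E$, and taking homotopy orbits,
gives the natural cofiber sequence
\[
\Sigma E_{h\T}\to E\to(S^{2-\C}\wedge E)_{h\T},
\]
whose first map is this transfer. Passing to cofibers gives \eqref{eq:factor}.

\subsection{Goodwillie calculus}
\label{subsec:calculus}

A functor from spaces to spectra is $d$-excisive if it takes strongly
cocartesian $(d+1)$-cubes to cubes with zero total cofiber. Every functor $G$
has a universal map $G\to P_dG$ to a $d$-excisive functor. The operation $P_d$
is exact and commutes with homotopy colimits, and $P_0G$ is constant at $G(*)$.
The $j$th layer is the fiber of $P_jG\to P_{j-1}G$. Restriction to based spaces
commutes with $P_d$, and is an equivalence on homogeneous functors of positive
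degree. See \cite{Go03} and \cite[\S\S6.1.1--6.1.2]{Lu17}.

We use Arone's description of the tower of a mapping space \cite{Ar99}; see
also \cite{AK02}. Let $K$ be a finite complex of dimension $r$, and let
$\Phi(F)=\widetilde{\Map(K,F)}$.
\begin{enumerate}
\item The $j$th layer of $\Phi$ is
$\bigl(D(K^j/\Delta)\wedge\widetilde F^{\wedge j}\bigr)_{h\Sigma_j}$,
compatibly with homeomorphisms of $K$. Here $\Delta$ is the fat diagonal, and
$K/\varnothing=K_+$.
\item If $F$ is $(k-1)$-connected with $k>r$, then the tower converges at $F$,
and the fiber of $\Phi(F)\to P_d\Phi(F)$ has no homotopy below degree
$(d+1)(k-r)$.
\end{enumerate}
These are stated there for based $F$, and hold for unbased $F$ by the previous
paragraph.

\subsection{Differential topology}
\label{subsec:topology}

We use four standard theorems.
\begin{enumerate}
\item Let $V$ be a manifold with no compact components, and let $\mathcal A$ be
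an open set of tangent planes of dimension $\dim V$ in a manifold $\Omega$.
Suppose the tangent plane field of an embedding $f\colon V\to\Omega$ is
homotopic, through plane fields along $f$, to one with values in $\mathcal A$.
Then $f$ is isotopic to an embedding whose tangent planes lie in $\mathcal A$.
This is Gromov's theorem on directed embeddings; see \cite[\S4.5]{EM02}.
\item An $n$-manifold built from finitely many handles of index less than $l$,
where $n\geq2l$, is diffeomorphic to $S\times D^{n-2l}$ for a compact
$2l$-manifold $S$, after rounding corners \cite{Wa66}. (The attaching spheres
and their framings compress, one handle at a time, by general position.)
\item Let $f\colon X\to Y$ map a compact $2s$-manifold to a finite complex, and
let the stable normal bundle of $X$ be identified with the pullback of a bundle
on $Y$. Then finitely many surgeries on the interior of $X$ make $f$
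$s$-connected \cite[Theorem 1.2]{Wa99}.
\item Let $X$ be a compact connected cobordism with one end $M$. If $(X,M)$ is
$s$-connected and $s\leq\dim X-4$, then $X$ has a handle decomposition on $M$
with no handles of index at most $s$ \cite{Wa71}.
\end{enumerate}

\begin{thebibliography}{WWW99}

\bibitem[AK02]{AK02} S.~T. Ahearn and N.~J. Kuhn, \emph{Product and other fine
structure in polynomial resolutions of mapping spaces}, Algebr. Geom. Topol.
\textbf{2} (2002), 591--647.

\bibitem[Ar99]{Ar99} G.~Arone, \emph{A generalization of Snaith-type
filtration}, Trans. Amer. Math. Soc. \textbf{351} (1999), 1123--1150.

\bibitem[CG86]{CG86} J.~Cheeger and M.~Gromov, \emph{Collapsing Riemannian
manifolds while keeping their curvature bounded. I}, J. Differential Geom.
\textbf{23} (1986), 309--346.

\bibitem[CR96]{CR96} J.~Cheeger and X.~Rong, \emph{Existence of polarized
$F$-structures on collapsed manifolds with bounded curvature and diameter},
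Geom. Funct. Anal. \textbf{6} (1996), 411--429.

\bibitem[Cl77]{Cl77} C.~H. Clemens, \emph{Degeneration of K\"ahler manifolds},
Duke Math. J. \textbf{44} (1977), 215--290.

\bibitem[EM02]{EM02} Y.~Eliashberg and N.~Mishachev, \emph{Introduction to the
$h$-principle}, Grad. Stud. Math. 48, Amer. Math. Soc., 2002.

\bibitem[Go85]{Go85} T.~G. Goodwillie, \emph{Cyclic homology, derivations, and
the free loopspace}, Topology \textbf{24} (1985), 187--215.

\bibitem[Go03]{Go03} T.~G. Goodwillie, \emph{Calculus III: Taylor series},
Geom. Topol. \textbf{7} (2003), 645--711.

\bibitem[Gr82]{Gr82} M.~Gromov, \emph{Volume and bounded cohomology}, Publ.
Math. IH\'ES \textbf{56} (1982), 5--99.

\bibitem[GL80]{GL80} M.~Gromov and H.~B. Lawson, \emph{The classification of
simply connected manifolds of positive scalar curvature}, Ann. of Math.
\textbf{111} (1980), 423--434.

\bibitem[KM63]{KM63} M.~Kervaire and J.~Milnor, \emph{Groups of homotopy
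spheres. I}, Ann. of Math. \textbf{77} (1963), 504--537.

\bibitem[Ku04]{Ku04} N.~J. Kuhn, \emph{Tate cohomology and periodic
localization of polynomial functors}, Invent. Math. \textbf{157} (2004),
345--370.

\bibitem[Lu17]{Lu17} J.~Lurie, \emph{Higher algebra}, 2017.

\bibitem[Mc01]{Mc01} R.~McCarthy, \emph{Dual calculus for functors to spectra},
Contemp. Math. \textbf{271} (2001), 183--215.

\bibitem[NS18]{NS18} T.~Nikolaus and P.~Scholze, \emph{On topological cyclic
homology}, Acta Math. \textbf{221} (2018), 203--409.

\bibitem[PP03]{PP03} G.~P. Paternain and J.~Petean, \emph{Minimal entropy and
collapsing with curvature bounded from below}, Invent. Math. \textbf{151}
(2003), 415--450.

\bibitem[PP09]{PP09} G.~P. Paternain and J.~Petean, \emph{Collapsing manifolds
obtained by Kummer-type constructions}, Trans. Amer. Math. Soc. \textbf{361}
(2009), 4077--4090.

\bibitem[Ro93]{Ro93} X.~Rong, \emph{The existence of polarized $F$-structures
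on volume collapsed $4$-manifolds}, Geom. Funct. Anal. \textbf{3} (1993),
474--501.

\bibitem[To15]{To15} R.~Torres, \emph{Some examples of vanishing Yamabe
invariant and minimal volume, and collapsing of inequivalent smoothings and
PL-structures}, arXiv:1502.03731.

\bibitem[Wa66]{Wa66} C.~T.~C. Wall, \emph{Classification problems in
differential topology. IV. Thickenings}, Topology \textbf{5} (1966), 73--94.

\bibitem[Wa71]{Wa71} C.~T.~C. Wall, \emph{Geometrical connectivity. I}, J.
London Math. Soc. (2) \textbf{3} (1971), 597--604.

\bibitem[Wa99]{Wa99} C.~T.~C. Wall, \emph{Surgery on compact manifolds}, 2nd
ed., Math. Surveys Monogr. 69, Amer. Math. Soc., 1999.

\end{thebibliography}

\end{document}
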